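# The exponential threshold for algebraic constructions in the Zarankiewicz problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $z(n;s,t)=\Theta(n^{2-1/s})$ for $t\ge 2^{s+o(s)}$, and that $\mathrm{ex}(n,K_{s,t})=\Theta(n^{2-1/s})$ for $t\ge 2^{9s/4+o(s)}$. The best previous thresholds, due to Bukh, were $3^{s+o(s)}$ and $9^{s+o(s)}$. We also prove a matching obstruction. In large characteristic, a graph of this density that is defined by an algebraic hypersurface of bounded complexity, and in which any $s$ vertices have a zero-dimensional common neighbourhood, must contain $K_{s,2^{s-2}}$. So the Zarankiewicz threshold for such constructions is exactly $2^{s+o(s)}$, and none of them is $K_{s,s}$-free for any $s\ge4$.

## 1. Introduction

Let $z(n;s,t)$ be the maximum number of edges in a bipartite graph with $n$ left and $n$ right vertices in which no $s$ left vertices have $t$ common neighbours. Kővári, Sós and Turán [11] proved that $z(n;s,t)$ and $\mathrm{ex}(n,K_{s,t})$ are $O(n^{2-1/s})$. A central problem of extremal graph theory is to decide how large $t$ must be for this bound to be tight.

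It is tight for $t\ge s$ when $s=2$, and when $s=3$ by Brown's construction [3]. Norm graphs [10, 1] give tightness for $t>(s-1)!$. For large $s$ the best results are those of Bukh [4]:
$$z(n;s,t)=\Theta(n^{2-1/s})\ \text{ for } t>3^{s+o(s)},\qquad \mathrm{ex}(n,K_{s,t})=\Theta(n^{2-1/s})\ \text{ for } t>9^s s^{4s^{2/3}}.$$
The base $9$ also appears in the recent work [5]. All these constructions are algebraic.

In the other direction, Blagojević, Bukh and Karasev [2] found topological obstructions over $\mathbb R$ to generalizing the known constructions for $K_{2,2}$ and $K_{3,3}$. Mészáros, Rónyai and Szabó [13] suggested that $\mathrm{ex}(n,K_{4,6})=o(n^{7/4})$.

The same threshold question underlies recent work on the generalized Turán number $\mathrm{ex}(n,K_{a,b},K_{s,t})$ for $s\le3$ [8, 9, 14, 15]. We explain the connection in Section 7.

### Results

Throughout, $s\ge2$ is fixed, and
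$$r=\lceil 2s^{2/3}\rceil,\qquad \omega(s)=(8s^4)^r .$$
Note that $\omega(s)=2^{o(s)}$ as $s\to\infty$.

**Theorem 1.** If $t>2^s\omega(s)$, then $z(n;s,t)=\Theta(n^{2-1/s})$.

**Theorem 2.** If $t>2^{9s/4}\omega(s)$, then $\mathrm{ex}(n,K_{s,t})=\Theta(n^{2-1/s})$. In particular, $t\ge 4.76^s$ suffices for large $s$.

Our third theorem shows that the base $2$ is optimal for algebraic constructions, in the following sense.

An *algebraic graph of dimension $s$ and complexity at most $M$* over $\mathbb F_q$ consists of varieties $X$, $Y$ and $E\subseteq X\times Y$ with
$$\dim X\le s,\qquad \dim Y\le s,\qquad \dim E\le 2s-1.$$
Each is defined over $\mathbb F_q$ by at most $M$ equations and inequations of degree at most $M$ in at most $M$ variables. They need not be irreducible. The left and right vertex sets are $X(\mathbb F_q)$ and $Y(\mathbb F_q)$, and the edge set is $E(\mathbb F_q)$.

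Write $E_x$ for the variety $\{y:(x,y)\in E\}$. Call a subgraph $G$ *zero-dimensional* if, whenever distinct left vertices $x_1,\dots,x_s$ have a common neighbour in $G$, the variety $E_{x_1}\cap\dots\cap E_{x_s}$ has finitely many points over $\overline{\mathbb F}_q$. Common neighbourhoods are bounded in just this way in [1, 3, 4, 10] and in this paper.

**Theorem 3.** Fix $s$ and $M$. Consider a sequence of algebraic graphs of dimension $s$ and complexity at most $M$, over fields $\mathbb F_q$ whose characteristics tend to infinity. From each, delete $o(q^{2s-1})$ edges to obtain a graph $G$. Suppose that these graphs are zero-dimensional and have $\Omega(q^{2s-1})$ edges. Then all but finitely many of them contain $s$ left vertices with at least $2^{s-2}$ common neighbours.

The graphs used to prove Theorem 1 satisfy these hypotheses. This gives the following.

**Corollary 4.** Let $\tau(s)$ be the least $t$ for which some sequence as in Theorem 3 has no $s$ left vertices with $t$ common neighbours. Then
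$$2^{s-2}<\tau(s)\le 2^s\omega(s)+1 .$$
In particular, $\tau(s)=2^{s+o(s)}$, and $\tau(s)>s$ for every $s\ge4$.

The bound $2^{s-2}$ is attained for $s=2$ by point–line incidence graphs, and for $s=3$ by Brown's graph. These are exactly the cases in which $2^{s-2}<s$.

Theorem 3 is not an upper bound on $\mathrm{ex}(n,K_{s,t})$, and the problem for arbitrary graphs remains open. For the Turán problem, the best base for such constructions is now known only to lie between $2$ and $2^{9/4}$. For small $s$, norm graphs remain better than Theorems 1 and 2.

### Method

The constructions follow Bukh's framework [4]. One works in a space of dimension larger than $s$, controls intersections by Hilbert functions, and cuts down to a random subvariety on which any $s$ points impose independent conditions. The bases $3$ and $9$ come from using cubics. Quadrics alone have too few coefficients for the required union bound.

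We repair this by adding high powers of only $r=o(s)$ variables, which costs a subexponential factor. We then bound the dimension of the set of quadratic dependencies using isotropic subspaces.

For Theorem 3, the pigeonhole principle forces an intersection point of multiplicity at least $2^{s-2}$. A local monodromy argument converts this multiplicity into distinct $\mathbb F_q$-rational common neighbours.

### Standard facts

Irreducible components are taken over an algebraically closed field. We use the following results.

* **Bézout's inequality** [6, Example 12.3.1]. The common zero set of polynomials of degrees at most $d_1,\dots,d_k$, where all $d_i\ge1$, has at most $\prod d_i$ irreducible components.
* **Lang–Weil** [12]. A constructible set of dimension $w$ and bounded complexity has $O(q^w)$ points over $\mathbb F_q$. If it is a geometrically irreducible variety defined over $\mathbb F_q$, it has $(1+o(1))q^w$ points.
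* **Multiplicity** [6, Corollary 12.4]. Suppose $k$ functions on a smooth $k$-dimensional variety have an isolated common zero, and vanish there to orders at least $a_1,\dots,a_k$. Then the multiplicity of that zero is at least $\prod a_i$.

## 2. Quadrics with a few high-degree terms

Put $d=4s^2$, fix a prime $p>d$, and let $K=\overline{\mathbb F}_p$. In Sections 2–4, $q$ tends to infinity through powers of $p$, and implied constants are independent of $q$.

Fix $m\ge1$ and put $N=r+m$. Use coordinates $(u_1,\dots,u_r,v_1,\dots,v_m)$ on $\mathbb A^N$. A *quadric* means a polynomial of degree at most two. Let
$$\mathcal L=\operatorname{span}\bigl(\{\text{quadrics in }u,v\}\cup\{u_i^j:1\le i\le r,\ 0\le j\le d\}\bigr),$$
and let $\mathcal H$ be the space of all polynomials of degree at most $d$ on $\mathbb A^N$. Random elements of these spaces have independent uniform coefficients in $\mathbb F_q$. We write $V(\cdot)$ for the common zero set over $K$.

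If a space of polynomials restricts to a space of dimension at least $H$ on a variety $C$, then a random member vanishes on $C$ with probability at most $q^{-H}$. We use this in two cases, both with $C$ irreducible.

* If a coordinate $z$ is nonconstant on $C$, then $1,z,\dots,z^d$ are linearly independent on $C$.
* If $\dim C\ge r+1$, then some $r+1$ coordinates are algebraically independent on $C$. So quadrics restrict to a space of dimension at least $\binom{r+3}{2}$.

**Lemma 5.** Let $f_1,\dots,f_m\in\mathcal L$ and $h_1,\dots,h_r\in\mathcal H$ be independent and random. With probability $1-O(q^{-4s^2-1})$,
$$|V(f_1,\dots,f_m,h_1,\dots,h_r)|\le 2^m\omega(s).$$

*Proof.* **Step 1: a single fibre.** Put $H=\binom{r+3}{2}$. Let $\mathcal B$ be the set of $m$-tuples of quadrics on $\mathbb A^m$ whose common zero set has dimension at least $r+1$. This set is constructible and defined over $\mathbb F_p$. We claim that
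$$\operatorname{codim}\mathcal B\ge(r+1)H. \tag{1}$$

Expose random quadrics $Q_1,\dots,Q_m$ one at a time. Call step $i$ a *failure* if $Q_i$ vanishes on a component of $V(Q_1,\dots,Q_{i-1})$ of dimension at least $r+1$. Conditionally on the past, a failure has probability at most $2^mq^{-H}$.

While the zero set has dimension at least $r+1$, each step that is not a failure lowers its dimension. The initial dimension is $m$, and there are $m$ steps. So membership in $\mathcal B$ requires at least $r+1$ failures, and has probability $O(q^{-(r+1)H})$. This holds for every power $q$ of $p$. Applying Lang–Weil over fields where a top-dimensional component of $\mathcal B$ is defined gives (1).

**Step 2: all fibres.** For each $u\in K^r$, restriction to $\{u\}\times\mathbb A^m$ maps $\mathcal L$ linearly onto the space of quadrics in $v$. Hence, by (1), the set
$$\{(u,f_1,\dots,f_m):(f_1(u,\cdot),\dots,f_m(u,\cdot))\in\mathcal B\}$$
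has codimension at least $(r+1)H$ in $\mathbb A^r\times\mathcal L^m$. Its projection to $\mathcal L^m$ is constructible, is independent of $q$, and has codimension at least
$$(r+1)H-r>r^3/2\ge4s^2 .$$
Thus, with probability $1-O(q^{-4s^2-1})$, the set $V(f_1,\dots,f_m)$ meets every fibre $\{u\}\times\mathbb A^m$, $u\in K^r$, in dimension at most $r$.

**Step 3: the other components.** Call an irreducible variety *horizontal* if some $u_j$ is nonconstant on it. With probability $1-O(q^{-d-1})$, no $f_i$ vanishes on a horizontal component of $V(f_1,\dots,f_{i-1})$.

In that event, every horizontal component of $V(f_1,\dots,f_i)$ is properly contained in a horizontal component of $V(f_1,\dots,f_{i-1})$. By induction it has dimension at most $N-i$. A component that is not horizontal lies in a fibre. Together with Step 2, this gives
$$\dim V(f_1,\dots,f_m)\le r.$$

Now expose $h_1,\dots,h_r$. With probability $1-O(q^{-d-1})$, none of them vanishes on a positive-dimensional component of the preceding zero set. The final zero set $T$ is then finite.

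**Step 4: counting.** Put $e=d/2$. Choose $c_i\in K$ different from the $v_i$-coordinate of every point of $T$, and substitute $v_i=w_i^e+c_i$ for $1\le i\le m$. Since $p\nmid e$, the new system has exactly $e^m|T|$ solutions $(u,w)$.

Each $f_i$ now has degree at most $d$, and each $h_j$ has degree at most $de$. Bézout's inequality gives $e^m|T|\le d^m(de)^r$. Hence $|T|\le2^m(8s^4)^r$. ∎

## 3. Proof of Theorem 1

Take $m=s$. Let $\mathcal P$ be the space of polynomials of degree at most $s-1$ on $X=\mathbb A^s$. Choose $F\in\mathcal P\otimes\mathcal L$ and $h_1,\dots,h_r\in\mathcal H$ independently at random, and set
$$Y=V(h_1,\dots,h_r),\qquad E=\{(x,y)\in X\times Y:F(x,y)=0\}.$$

Evaluations at any $s$ distinct points $x_1,\dots,x_s\in\mathbb F_q^s$ are linearly independent on $\mathcal P$. So $F(x_1,\cdot),\dots,F(x_s,\cdot)$ are independent random elements of $\mathcal L$. There are at most $q^{s^2}$ such tuples. By Lemma 5, with probability $1-o(1)$, every intersection $E_{x_1}\cap\dots\cap E_{x_s}$ has at most $2^s\omega(s)$ points over $K$.

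Our random polynomials come from spaces containing all affine functions. Their values at distinct points are therefore uniform and pairwise independent. Apply Chebyshev's inequality first to the $h_j$ and then to $F$. With probability $1-o(1)$,
$$|Y(\mathbb F_q)|=(1+o(1))q^s,\qquad |E(\mathbb F_q)|=(1+o(1))q^{2s-1}.$$

Given large $n$, take the largest power $q$ of $p$ with $2q^s\le n$, and add isolated vertices. This gives the lower bound. The upper bound is [11]. ∎

With probability $1-O(1/q)$ we also have $\dim Y\le s$ and $\dim E\le2s-1$. Indeed, a polynomial with a uniform constant term vanishes on a given nonempty variety with probability at most $1/q$. The complexity is bounded in terms of $s$ alone, and $p$ may be any prime greater than $4s^2$. Letting $p\to\infty$, with $q$ a sufficiently large power of $p$, proves the upper bound in Corollary 4.

## 4. Proof of Theorem 2

Call a finite set of points in $\mathbb A^N$ *independent* if the evaluations at these points are linearly independent on the space of quadrics. A *circuit* is a minimal dependent set.

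**Lemma 6.** Every circuit has at least four points. For $4\le\ell\le N$, the set of ordered circuits of size $\ell$ has dimension at most
$$\frac{\ell N}{2}+\frac{(\ell-2)(\ell+4)}8 .$$

*Proof.* Let $x_1,\dots,x_\ell$ be a circuit. There are $c_i\in K$, all nonzero, with $\sum c_iQ(x_i)=0$ for every quadric $Q$. Choose $\lambda_i$ with $\lambda_i^2=c_i$. Let $A$ be the $(N+1)\times\ell$ matrix whose $i$th column is $\lambda_i(1,x_i)$.

The relation says that $AA^{\mathsf T}=0$. So the row space of $A$ is totally isotropic for the standard bilinear form on $K^\ell$, and its dimension $j$ is at most $\ell/2$. A circuit has at least two distinct points, so $j\ge2$. Hence $\ell\ge4$.

In odd characteristic, the variety of totally isotropic $j$-dimensional subspaces of $K^\ell$ has dimension $j(\ell-j)-\binom{j+1}2$. The possible matrices $A$ of rank $j$ therefore form a set of dimension at most
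$$j(N+1)+j(\ell-j)-\binom{j+1}2=j\Bigl(N+\ell+\frac12\Bigr)-\frac32j^2 .$$
This expression is increasing for real $j\le\ell/2$. At $j=\ell/2$ it equals $\ell N/2+\ell^2/8+\ell/4$.

The matrix determines the circuit, and all its nonzero scalar multiples give the same circuit. Subtracting one gives the stated bound. ∎

Now take
$$N=\max\{\lfloor9s/4\rfloor+2,\ s+r\},\qquad m=N-r.$$
Since $2\le r\le2s$, we have $s\le m\le9s/4$ and $9s/4+1<N\le4s$. Choose independently at random
$$g_1,\dots,g_{m-s}\in\mathcal L,\qquad h_1,\dots,h_r\in\mathcal H,\qquad F\in\mathcal L\otimes\mathcal L .$$

**The vertices.** Let $S\subseteq\mathbb F_q^N$ be the common zero set of the $N-s$ polynomials $g_i,h_j$. By Chebyshev's inequality, $|S|=(1+o(1))q^s$ with probability $1-o(1)$.

Any $\ell-1$ points of a circuit of size $\ell$ are independent. So a given circuit in $\mathbb F_q^N$ lies in $S$ with probability at most $q^{-(N-s)(\ell-1)}$. By Lemma 6, the expected number of circuits of size $\ell$ in $S$ is $O(q^{\gamma_\ell})$, where
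$$\gamma_\ell=\frac{\ell N}2+\frac{(\ell-2)(\ell+4)}8-(N-s)(\ell-1)
=s-(\ell-2)\Bigl(\frac N2-s-\frac{\ell+4}8\Bigr).$$
For $4\le\ell\le s$, the last bracket is positive because $N>9s/4+1$.

Delete one point from each circuit of size at most $s$ in $S$, by a rule that does not depend on $F$. By Markov's inequality, with probability $1-o(1)$ the remaining set $S'$ has $(1+o(1))q^s$ points. Any $s$ distinct points of $S'$ are independent.

**The edges.** Take two copies of $S'$, and join $x$ on the left to $y$ on the right when $F(x,y)=0$. By Chebyshev's inequality, there are $(1+o(1))q^{2s-1}$ edges with probability $1-o(1)$.

Fix any independent $s$-tuple $x_1,\dots,x_s$ in $\mathbb F_q^N$, not necessarily in $S$. Then
$$F(x_1,\cdot),\dots,F(x_s,\cdot),g_1,\dots,g_{m-s}$$
are $m$ independent random elements of $\mathcal L$, independent of the $h_j$. So Lemma 5 applies to them. It also applies with $F(\cdot,x_i)$ in place of $F(x_i,\cdot)$.

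There are at most $q^{sN}\le q^{4s^2}$ tuples. Hence, with probability $1-O(1/q)$, any $s$ vertices on either side have at most
$$2^m\omega(s)\le2^{9s/4}\omega(s)<t$$
common neighbours. The graph is then $K_{s,t}$-free. Take the largest power $q$ of $p$ with $3q^s\le n$, and add isolated vertices. ∎

## 5. Forcing a point of high multiplicity

The next proposition holds in every characteristic and for any number $c$ of adjacency equations. It requires no algebraic structure on the left vertex set.

**Proposition 7.** Let $c\ge1$, and let $y$ be a smooth $\mathbb F_q$-point of an $sc$-dimensional irreducible variety $Y$. Let $A$ be a finite set with $|A|\ge2s\,q^{(s-1)c-1}$. To each $x\in A$ assign $c$ functions, defined over $\mathbb F_q$, that are regular and zero at $y$.

Then there are distinct $x_1,\dots,x_s\in A$ such that the differentials at $y$ of their $sc$ functions span a space of dimension at most $sc-(s-2)$. If $y$ is an isolated common zero of these functions, its multiplicity is at least $2^{s-2}$.

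*Proof.* For each $x$, choose a $c$-dimensional subspace $W_x\subseteq T_y^*Y\cong\mathbb F_q^{sc}$ containing the differentials of its functions. Fix a nonzero covector $a$. Choose $b\notin\langle a\rangle$ uniformly at random, and put $P=\langle a,b\rangle$.

If $a\in W_x$, then $P\cap W_x\ne0$. Otherwise $P\cap W_x\ne0$ with probability
$$\frac{q^{c+1}-q}{q^{sc}-q}\ge\frac12q^{c+1-sc}.$$
So some choice of $P$ meets $W_{x_1},\dots,W_{x_s}$ nontrivially, for distinct $x_1,\dots,x_s$. For this choice,
$$\dim(P+W_{x_1}+\dots+W_{x_s})\le2+s(c-1).$$
This is the first assertion. After an invertible linear change of the $sc$ functions, at least $s-2$ of them vanish to order at least two at $y$. The multiplicity bound follows. ∎

Suppose a graph has $n\asymp q^{sc}$ vertices and $\Omega(n^{2-1/s})$ edges whose right endpoints are smooth points of $Y$. Then some such endpoint has degree $\Omega(q^{(s-1)c})$, and Proposition 7 applies. So no argument that counts common neighbours with multiplicity, as Bézout's theorem does, can give a bound below $2^{s-2}$.

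To prove Theorem 3, we must produce distinct common neighbours, all defined over $\mathbb F_q$.

## 6. Proof of Theorem 3

Suppose the theorem is false. Pass to a subsequence in which no $s$ left vertices have $2^{s-2}$ common neighbours.

### Step 0. Passage to characteristic zero

Let $k$ be a nonprincipal ultraproduct of the fields $\mathbb F_q$. It has characteristic zero and cardinality at most the continuum, so we may regard it as a subfield of $\mathbb C$. Since the complexity is bounded, the sequence defines varieties $X,Y,E$ over $k$.

Conversely, any variety or morphism over $k$ is represented by a sequence of bounded complexity. Dimension, fibre dimension, smoothness and geometric irreducibility are first-order properties of the coefficients in bounded complexity. They therefore transfer between $k$ and almost all $\mathbb F_q$, in the sense of the ultrafilter. All counting statements below refer to almost all $q$.

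Call a point of $E(k)$ a *$G$-edge* if it is represented by edges of the graphs $G$. Zero-dimensionality gives:

$(*)$ If $(x_1,y),\dots,(x_s,y)$ are $G$-edges with the $x_i$ distinct, then $\bigcap_iE_{x_i}$ is finite over $\mathbb C$.

Some geometrically irreducible component of $E$ has dimension $2s-1$ and is defined over $k$. Otherwise, all $k$-points would lie in components of smaller dimension or in intersections of distinct conjugate components. This would give $|E(\mathbb F_q)|=O(q^{2s-2})$.

Replace $E$ by such a component. We may also replace it by any dense open subset defined over $k$. These operations preserve $(*)$. By Lang–Weil, $G$ still has $(1+o(1))q^{2s-1}$ edges in $E$.

Replace $X$ and $Y$ by the closures of the two projections of $E$. Both have dimension $s$. Otherwise $E$ would be open and dense in $X\times Y$, with $\dim Y\ge s-1\ge1$, and a right vertex of degree at least $s$ would contradict $(*)$.

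By generic smoothness, we may now assume that $X,Y,E$ and both projections from $E$ are smooth. Locally, $E$ is given by one equation $f(x,y)=0$, with $d_xf\ne0$ and $d_yf\ne0$. Define the two Gauss maps
$$\alpha:E\to\mathbb P(T^*X),\quad(x,y)\mapsto(x,[d_xf]),$$
$$\beta:E\to\mathbb P(T^*Y),\quad(x,y)\mapsto(y,[d_yf]).$$
All three varieties have dimension $2s-1$. Shrink $E$ so that $d\beta$ has constant rank.

### Step 1. Both Gauss maps are local isomorphisms

Consider the mixed Hessian $\partial_x\partial_yf$ as a bilinear form on $\ker d_xf\times\ker d_yf$. Its left kernel is $\ker d\beta$, and its right kernel is $\ker d\alpha$. Both factors have dimension $s-1$, so it suffices to show that $d\beta$ is invertible.

Suppose it is not. Then $\dim\beta(E)\le2s-2$, so some fibre of $\beta$ contains $\Omega(q)$ edges of $G$. Over $k$, some fibre therefore contains infinitely many $G$-edges. Choose $s$ of them, $(x_1,y),\dots,(x_s,y)$, in a single irreducible component $\Gamma\times\{y\}$ of that fibre.

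Choose analytic coordinates $(w,z)\in\mathbb C^{s-1}\times\mathbb C$ on $Y$ such that, near $(x_1,y)$, the hypersurface $E$ is given by $z=\varphi(x,w)$. In the corresponding coordinates $(w,z,\sigma)$ on $\mathbb P(T^*Y)$,
$$\beta=(w,\varphi,\partial_w\varphi).$$
By the constant rank theorem, the local image of $\beta$ lies in a hypersurface $\Phi(w,z,\sigma)=0$ with $d\Phi\ne0$. Since $E\to Y$ is a submersion, we have $\Phi_\sigma\ne0$ at $\beta(x_1,y)$.

Thus, for all $x$ near $x_1$, the function $\varphi(x,\cdot)$ solves the same first-order equation
$$\Phi(w,\varphi,\partial_w\varphi)=0.$$
Differentiating in $w$ shows that the graph of $(\varphi,\partial_w\varphi)$ is tangent to the characteristic vector field
$$\dot w=\Phi_\sigma,\qquad \dot z=\sigma\cdot\Phi_\sigma,\qquad \dot\sigma=-\Phi_w-\sigma\Phi_z .$$
This vector field does not depend on $x$. For $x\in\Gamma$ near $x_1$, all these graphs pass through $\beta(x_1,y)$, so they all contain its trajectory. Since $\Phi_\sigma\neq 0$, the trajectory projects to a nonconstant analytic arc $y(\tau)$ in $Y$, with $y(0)=y$. This arc lies in $E_x$ for all such $x$.

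A nonempty analytic open subset of $\Gamma$ is Zariski dense. Hence $\Gamma\times\{y(\tau)\}$ lies in the closure of $E$ for all small $\tau$. As $E$ is open in its closure, we have $(x_i,y(\tau))\in E$ for all $i$ and all sufficiently small $\tau$. This contradicts $(*)$.

### Step 2. A multiple point

Some right vertex of $G$ has $\Omega(q^{s-1})$ neighbours within $E$. Apply the first assertion of Proposition 7 with $c=1$, and pass to $k$. We obtain $G$-edges $(x_1^0,y^0),\dots,(x_s^0,y^0)$, with the $x_i^0$ distinct, such that the conormals of the $E_{x_i^0}$ at $y^0$ span a space of dimension at most two.

By $(*)$, the point $y^0$ is isolated in $\bigcap_iE_{x_i^0}$. As in Proposition 7, its multiplicity $\mu$ satisfies
$$\mu\ge2^{s-2}.$$

Let
$$Z=\{(x_1,\dots,x_s,y):(x_i,y)\in E\text{ for all }i\},$$
and let $\pi:Z\to X^s$ be the projection. Both $Z$ and $X^s$ are smooth of dimension $s^2$. Write $\mathbf x=(x_1,\dots,x_s)$ and $z^0=(\mathbf x^0,y^0)$.

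We use the local theory of finite holomorphic maps [7, Chapter 5, §2]. There are an arbitrarily small connected neighbourhood $U$ of $z^0$ and a ball $B$ around $\mathbf x^0$ such that $\pi:U\to B$ is a proper branched covering of degree $\mu$, with $z^0$ the only point above $\mathbf x^0$. By Step 1, we may take $U$ so small that $\alpha$ is injective on $\{(x_1,y):(\mathbf x,y)\in U\}$.

### Step 3. The local monodromy group is the full symmetric group

Let $R\subset U$ be the critical locus of $\pi$, and let $\Delta=\pi(R)$. Let $f_i$ be a local equation of $E$ near $(x_i^0,y^0)$, and put
$$\xi_i=d_xf_i(x_i,y),\qquad\eta_i=d_yf_i(x_i,y).$$
The tangent space of $Z$ is given by
$$\xi_i(\delta x_i)+\eta_i(\delta y)=0\qquad(1\le i\le s). \tag{2}$$
It follows that the Jacobian of $\pi$ is a unit times $\det(\eta_1,\dots,\eta_s)$.

Since $\beta$ is a local isomorphism, $(y,[\eta_1],\dots,[\eta_s])$ are local coordinates on $Z$. The generic determinant is an irreducible polynomial. This has two consequences at a general point of any component of $R$.

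* The Jacobian vanishes to order exactly one. So, in suitable coordinates, $\pi$ has the form $(z_1,z_2,\dots)\mapsto(z_1^2,z_2,\dots)$.
* There is a relation $\sum\lambda_i\eta_i=0$ with $\lambda_1\ne0$.

Let $\mathbf x$ be a general point of a component of $\Delta$. Since $\pi|_U$ is finite, we may assume that $\Delta$ is smooth at $\mathbf x$, and that both statements hold at every point $(\mathbf x,y)\in R$. At such a point, the image of $d\pi$ is $T_{\mathbf x}\Delta$. By (2), the nonzero covector
$$(\lambda_1\xi_1,\dots,\lambda_s\xi_s)$$
annihilates this image. It therefore spans the conormal line of $\Delta$ at $\mathbf x$.

In particular, $\mathbf x$ determines $[\xi_1]$, and hence determines $\alpha(x_1,y)$. By the injectivity of $\alpha$, it determines $y$. So there is exactly one critical point above $\mathbf x$, and a small loop around $\Delta$ at $\mathbf x$ acts on the $\mu$ sheets as a transposition.

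Since $B$ is simply connected, the conjugates of such loops generate the fundamental group of $B\setminus\Delta$. The monodromy action is transitive, because $U\setminus\pi^{-1}(\Delta)$ is connected. A transitive permutation group generated by transpositions is the full symmetric group. Hence the monodromy group is $S_\mu$.

### Step 4. Rational copies of $K_{s,\mu}$

Let $W$ be the variety of tuples $(\mathbf x,y_1,\dots,y_\mu)$ such that

* the $x_i$ are distinct, and the $y_j$ are distinct;
* each $(\mathbf x,y_j)$ is a point of $Z$ at which $d\pi$ is invertible.

This variety is defined over $k$ and is étale over $X^s$. So it is smooth of pure dimension $s^2$, and its irreducible components are disjoint.

Let $W_U$ be the part of $W$ where all $(\mathbf x,y_j)$ lie in $U$. For $B$ small enough that the $x_i$ stay distinct, $W_U$ is the covering of $B\setminus\Delta$ whose fibre consists of all orderings of the $\mu$ sheets. By Step 3 it is connected. It therefore lies in a single irreducible component $W_0$ of $W$.

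The point
$$w^0=(\mathbf x^0,y^0,\dots,y^0)$$
lies in the closure of $W_U$. Conversely, suppose the Zariski closure of a component of $W$ contains $w^0$. Then so does its analytic closure, so that component meets $W_U$. Thus $W_0$ is the *unique* component whose closure contains $w^0$.

Since $w^0$ is $k$-rational, $W_0$ is Galois invariant. It is therefore defined over $k$, as well as geometrically irreducible. By Lang–Weil,
$$|W_0(\mathbb F_q)|=(1+o(1))q^{s^2}.$$

For each $i$ and $j$, consider the map $W_0\to E$ sending a tuple to $(x_i,y_j)$. It is the composite of an étale map to $Z$ and a smooth map $Z\to E$. Its nonempty fibres therefore have dimension $s^2-(2s-1)$. So each edge belongs to $O(q^{s^2-2s+1})$ of the tuples in $W_0(\mathbb F_q)$.

The $o(q^{2s-1})$ deleted edges affect only $o(q^{s^2})$ tuples. Some tuple survives, and gives $s$ left vertices of $G$ with $\mu\ge2^{s-2}$ common neighbours. This contradiction proves Theorem 3. ∎

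## 7. A consequence for generalized Turán numbers

Let $2\le s<a\le b<t$. Janzer, Longbrake and Yepremyan [9] proved that $\mathrm{ex}(n,K_{a,b},K_{s,t})=\Theta(n^s)$ for $s\le3$ and large $t$. The optimal threshold $t=b+1$ was obtained for $s=2$ by Pohoata, Tidor and Yu [14]. For $s=3$ and even $b\ge6$ it was obtained by Hou, Hu and Wang [8]; see also [15]. Any such result requires graphs that attain the Kővári–Sós–Turán bound.

**Proposition 8.** A $K_{s,t}$-free graph on $n$ vertices with $\Omega(n^s)$ copies of $K_{a,b}$ has $\Omega(n^{2-1/s})$ edges.

*Proof.* Any $s$ vertices lie on the same side of only $O(1)$ copies. Hence each vertex lies in $O(n^{s-1})$ copies. By [11], only $O(n/C)$ vertices have degree greater than $Cn^{1-1/s}$. For a large constant $C$, there are therefore $\Omega(n^s)$ copies avoiding these vertices.

Each such copy contains a star with $s$ leaves, and each star lies in $O(1)$ copies. Thus
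$$\Omega(n^s)\le\sum_{v:\ \deg v\le Cn^{1-1/s}}(\deg v)^s\le(Cn^{1-1/s})^{s-1}\sum_v\deg v ,$$
which gives the claim. ∎

Consequently, zero-dimensional algebraic constructions as in Theorem 3, on $\Theta(q^s)$ vertices, cannot reach the threshold $t=b+1$ when $s<b<2^{s-2}$. We do not determine whether $\mathrm{ex}(n,K_{a,b},K_{s,t})=\Theta(n^s)$ for $s\ge4$ and large $t$.
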